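\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{com}{Comment}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Rat}{{\rm Rat}}
\newcommand{\Her}{{\rm Her}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Herman rings have codimension one\\ in the space of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the rational maps of degree $d\ge 3$ with a Herman ring form a set of Lebesgue measure zero, whose Hausdorff codimension is exactly one. More generally, we find the Hausdorff dimension of the set of maps with any given numbers of attracting, parabolic, Siegel, Cremer and Herman cycles. To each cycle of rings we attach a holomorphic function of the map, which plays the role of its rotation number. We show that these functions and the multipliers of indifferent cycles are independent. No arithmetic condition is needed for this. As a corollary, the Julia set depends continuously on the map at almost every rational map.
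\end{abstract}

\section{Introduction}

A rational map with a Herman ring is never $J$-stable in the space $\Rat_d$ of all rational maps of its degree. By this theorem of Ma\~n\'e~\cite{Ma}, the set $\Her_d$ of such maps lies in the bifurcation locus, and so it is nowhere dense~\cite{MSS}.

This says nothing about its measure. The bifurcation locus has positive Lebesgue measure~\cite{Re}. Moreover, in the real families of Blaschke products where the rings were discovered, they occur with positive probability~\cite{Ar},~\cite{He}. A parabolic basin or a Siegel disk comes with an indifferent cycle, which confines the map to a countable union of real algebraic hypersurfaces. A ring has no such cycle, and, as far as we know, it has not been decided whether $\Her_d$ is a null set.

In this paper we prove that it is, and that
$$\dim_H\Her_d=4d+1=\dim_{\R}\Rat_d-1,\qquad d\ge 3.$$
This is a special case of a metric form of the Fatou--Shishikura inequality. Consider the maps with at least $p$ parabolic, $s$ Siegel and $c$ Cremer cycles and at least $h$ cycles of Herman rings. If this set is not empty, we show that its real Hausdorff codimension is
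\begin{equation}\label{codim}
2p+s+c+h+\min(c,1).
\end{equation}
Thus a cycle of rings, which counts twice in the Fatou--Shishikura inequality, costs only one real dimension.

\begin{com}
The closest earlier results concern Brjuno rotation numbers. Risler~\cite{Ri} proved that near a Brjuno rotation of an annulus, the maps conjugate to it form a complex hypersurface in the space of all holomorphic maps of the annulus. Another proof is given by Goncharuk and Yampolsky~\cite{GY}. To describe a given family in this way, one has to know that it is transverse to these hypersurfaces. For the family $\lambda z^2(az+1)/(z+a)$, the parameters with a fixed ring of given Brjuno rotation number are described in~\cite{BFGH}. Theorem~\ref{indep} below provides the transversality at every rational map, for all its rings at once.
\end{com}

The plan of the proof is the following. Read in the linearizing coordinate of a ring of $f$, a nearby map $g$ is a perturbation of a rotation. Let $\theta(g)$ be its mean translation. Unless $\theta(g)$ is real to first order, all orbits drift across the ring, and the ring is destroyed. So the main point is that $d\theta\ne0$, and that the differentials coming from different cycles are independent. A linear relation between them gives a fixed point of the transfer operator
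$$T\psi(z)=\sum_{w:f(w)=z}\frac{\psi(w)}{f'(w)^2},$$
which is piecewise meromorphic and jumps across one invariant curve in each ring involved. We show that $T$ has no such fixed points.

\begin{com}
The contraction of $T$ was used by Thurston, see~\cite{DH}. Epstein~\cite{Ep} extended it to multiple poles along non-repelling cycles. Levin~\cite{Le1} expressed the differential of a multiplier through $\psi-T\psi$ for an explicit rational function $\psi$, and deduced that multipliers of non-repelling cycles are local coordinates. We use both techniques, and for maps without rings Theorem~\ref{indep} is essentially contained in these papers. For the purpose of counting Herman rings, an extension of Epstein's method is announced in~\cite{Ep}, and one is developed by McQuillan~\cite{McQ}. Cauchy transforms fixed by $T$ in the presence of rings are studied in~\cite{Le2}; see Comment~\ref{two}.
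\end{com}

Precise statements are in Sect.~\ref{form}. The independence is proved in Sect.~\ref{sindep}, and the formula~(\ref{codim}) in Sects.~\ref{supper}--\ref{slower}. In Sect.~\ref{sfam} we treat arbitrary holomorphic families.

We use the notation
$$S_r=\{w\in\C/\Z: |\im w|<r\},\qquad \av{u}=\int_0^1u(x)\,dx.$$
Functions on $S_r$ are identified with periodic functions on a strip, and $\|u\|$ is the supremum of $|u|$ over the domain of $u$.

\section{Formulation of main results}\label{form}
\subsection{Loci in the space of rational maps}

The space $\Rat_d$, $d\ge2$, is a complex manifold of dimension $2d+1$. Hausdorff measures ${\cal H}^k$ refer to any Riemannian metric on it.

\begin{defi}
$X_d(a,p,s,c,h)$ is the set of $f\in\Rat_d$ which have at least $a$ attracting, $p$ parabolic, $s$ Siegel and $c$ Cremer cycles, and at least $h$ cycles of Herman rings.
\end{defi}

Shishikura~\cite{Sh} proved that this set is non-empty if and only if
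\begin{equation}\label{fs}
a+p+s+c+2h\le 2d-2,\qquad h\le d-2
\end{equation}
(the existence part is Theorem 4 there).

\subsection{Main results}

\begin{theo}\label{main}
Assume~(\ref{fs}), and put
$$X=X_d(a,p,s,c,h),\qquad k=4d+2-(2p+s+c+h).$$

1. $X$ is a countable union of sets which are bi-Lipschitz equivalent to subsets of $\R^k$.

2. If $c=0$, then $\dim_HX=k$ and ${\cal H}^k(X)>0$.

3. If $c\ge1$, then $\dim_HX=k-1$ and ${\cal H}^{k-1}(X)>0$.
\end{theo}

\begin{coro}
For $d\ge3$, the set $\Her_d$ has positive and $\sigma$-finite ${\cal H}^{4d+1}$-measure. In particular, almost every rational map has no Herman ring.
\end{coro}

\begin{coro}
Outside a subset of $\Rat_d$ of Hausdorff dimension $4d+1$, the Fatou set of $f$ is a (possibly empty) union of attracting basins, and $g\mapsto J(g)$ is continuous at $f$ in the Hausdorff metric.
\end{coro}

Indeed, remove the maps with a parabolic, Siegel or Herman cycle, and apply Sullivan's theorem and the classification of periodic components, see~\cite{Mi}. The continuity follows in the usual way: repelling periodic points are dense in $J(f)$ and persist, and a compact subset of an attracting basin stays in the basin.

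\subsection{Rotation numbers and local coordinates}\label{coord}

Fix $f\in\Rat_d$, and a coordinate on the sphere in which $\infty$ is a repelling periodic point of $f$. We attach a holomorphic function on a neighborhood of $f$ in $\Rat_d$ to each cycle of the following three kinds. The period of the cycle is denoted by $n$.

{\bf (H)} {\it A cycle of Herman rings.} Let $\phi:S_R\to A$ be a conformal map onto one of the rings, so that $f^n(\phi(w))=\phi(w+\alpha)$ with $\alpha$ irrational. Given $r<R$, for $g$ near $f$ we can write
\begin{equation}\label{Fg}
F_g(w):=\phi^{-1}\circ g^n\circ\phi(w)=w+\alpha+u_g(w),\qquad w\in S_r.
\end{equation}
Here $u_g$ is holomorphic in $g$ and $u_f=0$, so $\|u_g\|=O(\dist(g,f))$. The function is
$$\theta(g)=\alpha+\av{u_g}.$$

{\bf (M)} {\it A periodic orbit with multiplier $\rho\ne1$, $0<|\rho|\le1$.} The function is the multiplier $\rho(g)$ of the continuation of this orbit.

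{\bf (P)} {\it A periodic orbit with multiplier $1$.} Let $b$ be a point of it, and $m\ge2$ the order of the zero of $f^n-{\rm id}$ at $b$. The derivative of order $m-1$ of $g^n-{\rm id}$ has a single, simple zero $b(g)$ near $b$. The function is
$$\chi(g)=g^n(b(g))-b(g).$$
It vanishes whenever $g^n$ has a fixed point of multiplicity $m$ near $b$.

\begin{theo}\label{indep}
For any collection of distinct cycles of $f$ of the kinds (H), (M), (P), the differentials at $f$ of the attached functions are linearly independent over $\C$. Hence these functions are part of a holomorphic coordinate system near $f$.
\end{theo}

\subsection{Arbitrary families}

Let $f_t$ be a holomorphic family of rational maps of degree $d$ over a complex manifold. Now rings may be present on an open set of parameters. We say that a ring $A$ of $f_{t_0}$, of period $n$ and rotation number $\alpha$, {\it persists} if the following holds. For all $t$ near $t_0$, the map $f_t^n$ is conformally conjugate to the rotation by $\alpha$ near an invariant analytic curve, and this curve tends to an invariant curve of $A$ as $t\to t_0$.

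\begin{theo}\label{fam}
In any holomorphic family, for almost every $t$, every Herman ring of $f_t$ with a Brjuno rotation number persists.
\end{theo}

\begin{com}
According to the recent preprints~\cite{Ge} (for Siegel disks) and~\cite{BT} (for Herman rings as well), all rotation domains of rational maps have Brjuno rotation numbers. Granting this, Theorem~\ref{fam} applies to all rings, and with~\cite{Ma} it gives a second proof that $\Her_d$ is null. None of our proofs depends on these preprints.
\end{com}

\section{Proof of Theorem~\ref{indep}}\label{sindep}
\subsection{Invariant functionals}

A tangent vector $\dot f$ to $\Rat_d$ at $f$ is a holomorphic section of the pullback by $f$ of the tangent bundle of the sphere. Every such section occurs, since both spaces have dimension $2d+1$. For a vector field $v$ we write $f^*v=(v\circ f)/f'$.

Take one of the cycles and put $G=f^n$. In case (H), let $\phi_i=f^i\circ\phi$, and call the union of the curves $\phi_i(\R/\Z)$, $0\le i<n$, the {\it support} of the cycle. In cases (M) and (P) the support is the orbit itself, and $b$ denotes the chosen point of it. In all cases $f$ maps the support bijectively onto itself and has no critical point on it.

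For a vector field $v$ holomorphic near the support, set
$$\tilde v=\sum_{i=0}^{n-1}(f^i)^*v$$
and define
\begin{equation}\label{delta}
\Delta(v)=
\begin{cases}
\displaystyle\int_0^1\frac{\tilde v(\phi(x))}{\phi'(x)}\,dx=\sum_{i=0}^{n-1}\int_0^1\frac{v(\phi_i(x))}{\phi_i'(x)}\,dx&\text{in case (H)},\\[3mm]
\displaystyle\rho\,\tilde v'(b)+\frac{G''(b)}{1-\rho}\,\tilde v(b)&\text{in case (M)},\\[3mm]
\tilde v(b)&\text{in case (P)}.
\end{cases}
\end{equation}

\begin{lem}\label{funct}
The differential at $f$ of the attached function is $\dot f\mapsto\Delta(\dot f/f')$. Moreover, $\Delta(f^*v)=\Delta(v)$ for every $v$.
\end{lem}

\begin{proof}
Let $\eta=\dot f/f'$. By the chain rule, the variation of $G$ is $\dot G=G'\tilde\eta$.

In case (H), since $G'(\phi(w))\phi'(w)=\phi'(w+\alpha)$, the variation of $u_g$ is
$$\frac{\dot G(\phi(w))}{\phi'(w+\alpha)}=\frac{\tilde\eta(\phi(w))}{\phi'(w)}.$$
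In case (M), the periodic point moves with speed $\dot b=\dot G(b)/(1-\rho)$, and $\dot\rho=\dot G'(b)+G''(b)\dot b=\Delta(\eta)$. In case (P), $G'(b)=1$, so $\dot\chi=\dot G(b)=\tilde\eta(b)$. This proves the first claim.

Replacing $v$ by $f^*v$ adds the field $y=G^*v-v$ to $\tilde v$. In case (H), $\phi^*y(x)=\phi^*v(x+\alpha)-\phi^*v(x)$ has mean zero. In the other two cases
$$y(b)=\frac{1-\rho}{\rho}\,v(b),\qquad y'(b)=-\frac{G''(b)}{\rho^2}\,v(b),$$
so again $y$ contributes nothing to~(\ref{delta}).
\end{proof}

\subsection{The identity}

Suppose that a non-trivial linear combination of the differentials vanishes. Discard the cycles whose coefficient is zero. Let $K$ be the union of the supports of the remaining ones, and $\Gamma\subset K$ the union of the curves. Each ring contains at most one curve of $\Gamma$. From now on $\Delta$ is the corresponding combination of the functionals~(\ref{delta}). Thus
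\begin{equation}\label{zero}
\Delta(f^*v)=\Delta(v),\qquad \Delta(\dot f/f')=0
\end{equation}
for all $v$ holomorphic near $K$ and all tangent vectors $\dot f$.

For $z\in\C$, the vector field $e_z(w)=1/(z-w)$ is holomorphic on the sphere except at $z$. Define
$$\psi(z)=\Delta(e_z),\qquad z\in\C\setminus K.$$
This function is holomorphic. For a single cycle of kind (M), it is the function considered in~\cite{Le1}.

\begin{lem}\label{fixed}
$\psi(z)=O(z^{-4})$ at infinity, and $T\psi=\psi$.
\end{lem}

\begin{proof}
For $v=1,w,w^2$, the section $f'v$ is a tangent vector. So $\Delta(v)=0$, which gives the first claim.

Let $z\notin K$ be neither a critical value nor $f(\infty)$. Its preimages $w_1,\dots,w_d$ are finite and are not in $K$. Consider the section
$$\dot f=e_z\circ f-f'\sum_{j=1}^d\frac{e_{w_j}}{f'(w_j)^2}.$$
The simple poles of the two terms at each $w_j$ cancel, and the section has no other poles. Therefore $\dot f$ is a tangent vector, and by~(\ref{zero}),
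$$0=\Delta(\dot f/f')=\Delta(f^*e_z)-\sum_{j=1}^d\frac{\psi(w_j)}{f'(w_j)^2}=\psi(z)-T\psi(z).\qedhere$$
\end{proof}

\paragraph{Singularities of $\psi$.}
By~(\ref{delta}), $\psi$ has a double pole at the points of a cycle of kind (M), and a simple pole at those of a cycle of kind (P).

Fix a small $\delta>0$. The sets $\phi_i(\{0<\pm\im w<\delta\})$ will be called the two {\it collars} of the curve $\phi_i(\R/\Z)$. The only term of $\psi$ which is singular near this curve is a non-zero multiple of
$$\int_0^1\frac{dx}{(z-\phi_i(x))\,\phi_i'(x)}.$$
For $z$ in one collar, move the path of integration to the level $\im x=\mp2\delta$ on the opposite side. This shows that $\psi$ is bounded on each collar and continues holomorphically across the curve. By the Residue Theorem, the two continuations of the integral differ at $z=\phi_i(w)$ by $\pm2\pi i/\phi_i'(w)^2\ne0$. Hence
\begin{equation}\label{jump}
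\psi\not\equiv0\ \text{ on at least one collar of each curve of }\Gamma.
\end{equation}

Let $\mu$ be the measure with density $|\psi|$ with respect to the area $d\sigma$. We have shown that $\mu$ is finite outside any neighborhood of the finite set $K\setminus\Gamma$.

\subsection{Contraction of the operator $T$}

\begin{lem}\label{align}
Let $V$ be a component of $\hat\C\setminus\Gamma$. If $\psi\equiv0$ on $V$, then $\psi\equiv0$ on $f^{-1}(V)$. Otherwise, for every component $U$ of $f^{-1}(V)$ there is a constant $t_U\ge0$ such that
\begin{equation}\label{tU}
\psi=t_U\,(\psi\circ f)(f')^2\ \text{ on }U,\qquad \sum_Ut_U\deg(f|_U)=1.
\end{equation}
\end{lem}

\begin{proof} (cf.~\cite{Ep},~\cite{Le1}.)
For each periodic orbit in $K$, let $B=\{|z-b|<\epsilon\}$, and remove from the sphere the sets $f^i(B)$, $0\le i<n$. Let $W_\epsilon$ be what is left. A point of $f^{-1}(W_\epsilon)\setminus W_\epsilon$ lies in one of the sets $f^{n-1}(B\setminus G^{-1}(B))$. Since $|\rho|\le1$,
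$$B\setminus G^{-1}(B)\subset\{\epsilon-C\epsilon^2\le|z-b|<\epsilon\}.$$
The poles of $\psi$ are at most double, so $\mu(f^{-1}(W_\epsilon)\setminus W_\epsilon)=O(\epsilon)$. By a change of variable and Lemma~\ref{fixed},
$$\int_{W_\epsilon}\Big(\sum_{f(w)=z}\frac{|\psi(w)|}{|f'(w)|^2}-|T\psi(z)|\Big)d\sigma_z=\mu(f^{-1}(W_\epsilon))-\mu(W_\epsilon)\le O(\epsilon).$$
The integrand is non-negative. Letting $\epsilon\to0$, we see that it vanishes almost everywhere.

Thus, for almost every $z$, each term of the sum $T\psi(z)=\psi(z)$ is $\psi(z)$ times a number in $[0,1]$. This gives the first claim. If $\psi\not\equiv0$ on $V$, the meromorphic function $\psi/((\psi\circ f)(f')^2)$ on $U$ takes values in $[0,1]$, so it is a constant $t_U$. The second equality in~(\ref{tU}) is then the equation $T\psi=\psi$.
\end{proof}

\subsection{Concluding argument}

\paragraph{No rings.}
If $\Gamma=\emptyset$, then $U=V=\hat\C$ and $t_U=1/d$. So $(\psi\circ G)(G')^2=d^n\psi$ near a point $b\in K$, where $\psi$ has a pole of order $l\in\{1,2\}$. The leading terms give $\rho^{2-l}=d^n$, contrary to $|\rho|\le1$.

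\paragraph{At least one ring.}
Call a collar, or a component of $\hat\C\setminus\Gamma$, {\it active} if $\psi\not\equiv0$ on it. Active components exist by~(\ref{jump}).

The map $f$ permutes the collars, mapping each one conformally onto the next. In particular, a collar $N$ lies in a component $U$ of $\hat\C\setminus f^{-1}(\Gamma)$. If $N$ is active, then by Lemma~\ref{align} so is $f(N)$, and
$$0<\mu(N)=t_U\,\mu(f(N))\le\mu(f(N))<\infty.$$
Going once around the cycle of $N$, we conclude that all its collars are active and that all the corresponding constants $t_U$ equal $1$.

Now let $V$ be an active component. Every boundary curve of $V$ has a collar in $V$, and this collar is active. The preceding collar therefore lies in a component $U$ of $f^{-1}(V)$ with $t_U=1$. By~(\ref{tU}), there is only one such component $U=U(V)$, and $f:U\to V$ has degree one.

The inverse map $V\to U$ thus takes {\it each} collar in $V$ to the preceding collar. So it extends continuously to $\overline V$ and takes $\partial V$ into $\Gamma$. Consequently $\partial U\subset\Gamma$. As $U$ is disjoint from $\Gamma$, it is a component of $\hat\C\setminus\Gamma$, and it is active.

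Since $f(U(V))=V$, the map $V\mapsto U(V)$ is injective, hence a permutation of the finitely many active components. So $f^q(V)=V$ for some $q\ge1$. The complement of $V$ has interior points, and by Montel's theorem $V$ lies in the Fatou set.

On the other hand, let $\gamma$ be a boundary curve of $V$, and $A$ the ring containing it. Since $A\cap\Gamma=\gamma$, one of the two halves of $A\setminus\gamma$ lies in $V$. The closure of this half meets the Julia set. The points of the Julia set in this closure are not on $\Gamma$, so they belong to $V$. This contradiction proves Theorem~\ref{indep}.

\begin{com}\label{two}
It is essential to take one curve in each ring. Consider the differential which equals $dw^2$, in the linearizing coordinates, on a cycle of invariant subannuli, and is zero elsewhere. It is a fixed point of $T$, cf.~\cite{Le2}. It reflects the fact that $d\theta$ can be computed along any invariant curve.
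\end{com}

\section{Theorem~\ref{main}: the upper bound}\label{supper}
\subsection{Drift across an annulus}

\begin{lem}\label{drift}
Let $\alpha$ be irrational, $0<r'<r$ and $\epsilon>0$. There is $\delta>0$ with the following property. If $u$ is holomorphic on $S_r$, $\|u\|<\delta$, and the map $w\mapsto w+\alpha+u(w)$ has an infinite forward orbit in $S_{r'}$, then
$$|\im\av u|\le\epsilon\|u\|.$$
\end{lem}

\begin{proof}
For $w\in S_{r'}$, the Fourier expansion of $u$ gives
$$\Big|\frac1M\sum_{j=0}^{M-1}u(w+j\alpha)-\av u\Big|\le\|u\|\sum_{l\ne0}e^{-2\pi|l|(r-r')}\Big|\frac1M\sum_{j=0}^{M-1}e^{2\pi ilj\alpha}\Big|.$$
By dominated convergence, we can fix $M$, independent of $u$, such that the right side is at most $\epsilon\|u\|/2$.

Let $w_0,w_1,\dots$ be the orbit, lifted to $\C$. For $j\le M$ we have $|w_j-w_0-j\alpha|\le M\|u\|$. Also $|u'|\le\|u\|/(r-r')$ on $S_{r'}$. Hence, for $\delta$ small,
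$$|w_M-w_0-M\alpha-M\av u|\le\frac{M\epsilon\|u\|}2+\frac{M^2\|u\|^2}{r-r'}\le M\epsilon\|u\|.$$
The same holds for each later block of $M$ steps. Add the estimates for the first $q$ blocks, take imaginary parts, divide by $qM$, and let $q\to\infty$.
\end{proof}

\subsection{Tangent planes}

The next lemma is classical, cf.~\cite[3.3.5]{Fe}.

\begin{lem}\label{cover}
Let $E\subset\R^N$. Suppose that for every $x\in E$ there is a $k$-dimensional linear subspace $P_x$ with $\dist(y-x,P_x)=o(|y-x|)$ as $y\to x$ in $E$. Then $E$ is a countable union of sets, on each of which the projection to some $k$ of the coordinates is bi-Lipschitz. If the first coordinate does not vanish identically on any $P_x$, it can be included among these $k$ coordinates.
\end{lem}

\begin{proof}
For $x\in E$ choose $k$ coordinates which form a basis of the dual of $P_x$, starting with the first one in the second case. Let $\pi$ be the projection to them. For some integer $j$,
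$$|y-x|\le j\,|\pi(y)-\pi(x)|\qquad\text{whenever }y\in E,\ |y-x|<1/j.$$
Group the points $x$ according to $(\pi,j)$, and cut each group into countably many sets of diameter less than $1/j$.
\end{proof}

\paragraph{Countably many pieces.}
For $g\in X$, mark $p$ parabolic, $s$ Siegel and $c$ Cremer cycles and $h$ cycles of rings. Fix a countable base of disks on the sphere, and record the following data.

(i) For each marked periodic orbit: its type and its period $n$; a closed disk of the base which contains exactly one fixed point of $g^n$, this point being on the orbit; the multiplicity of this fixed point; and, if the orbit is parabolic, its multiplier.

(ii) For each marked cycle of rings: its period $n$, and a finite union $Q$ of closed disks of the base which lies in one of the rings and contains an invariant curve of $g^n$.

There are countably many possible records. So it is enough to study the set $E$ of all maps which admit a marking with a given record. Fix $f\in E$, and let $g\to f$ within $E$. The marked periodic points of $g$ tend to those of $f$. For the functions attached to the marked cycles of $f$ in Sect.~\ref{coord}, we obtain the following.

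(a) For a parabolic cycle, $\rho(g)=\rho(f)$ in case (M), and $\chi(g)=\chi(f)=0$ in case (P).

(b) For a Siegel or Cremer cycle, $\log|\rho(g)|=0$.

(c) For a cycle of rings, $\im\theta(g)=o(\dist(g,f))$.

To see (c), note that $Q$ is compact in the ring $\phi(S_R)$ of $f$. So $Q\subset\phi(S_{r'})$ for some $r'<R$. Since $Q$ contains an invariant curve of $g^n$, the map $F_g$ in~(\ref{Fg}) has an infinite orbit in $S_{r'}$. Now apply Lemma~\ref{drift} with $r'<r<R$.

By Theorem~\ref{indep}, the real and imaginary parts of the forms $d\log\rho$, $d\chi$, $d\theta$ of all marked cycles are linearly independent over $\R$. By (a)--(c), the set $E$ is tangent at $f$ to the common kernel $P_f$ of $2p+s+c+h$ of them. This kernel has dimension $k$. Lemma~\ref{cover}, applied in countably many charts, proves part 1 of Theorem~\ref{main}. In particular, $\dim_HX\le k$.

\paragraph{Cremer cycles.}
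Let $c\ge1$, and let $\rho$ be the multiplier of the first marked Cremer cycle. By the same independence, $d\arg\rho$ does not vanish on $P_f$ for any $f\in E$. So we may use charts whose first coordinate is $(\arg\rho)/2\pi$, and apply the second claim of Lemma~\ref{cover}.

By Siegel's theorem, a cycle with a Diophantine rotation number is linearizable, see~\cite[\S11]{Mi}. Hence on $E$ the first coordinate takes values in the set ${\cal L}$ of Liouville numbers, which has Hausdorff dimension zero. Each piece is then bi-Lipschitz equivalent to a subset of ${\cal L}\times\R^{k-1}$, and $\dim_HX\le k-1$.

\section{Finishing the proof of Theorem~\ref{main}: the lower bound}\label{slower}
\subsection{Linearization up to a translation}

The following lemma is a form of Arnold's theorem~\cite{Ar}. We need the smallness condition to be linear in $\gamma$, so we include the proof, which is the standard Newton scheme.

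\begin{lem}\label{kam}
For every $r>0$ there are $\kappa,C>0$ as follows. Let $\gamma>0$, and let $\omega\in\R$ satisfy
\begin{equation}\label{dio}
\dist(l\omega,\Z)\ge\gamma/l^2,\qquad l=1,2,\dots
\end{equation}
To every $u$ holomorphic on $S_{4r}$ with $\|u\|\le\kappa\gamma$ one can assign a number $\lambda$, continuous in $u$, and a holomorphic function $\xi$ on $S_r$, such that $|\xi|\le r/4$, $|\xi'|\le1/4$ and
\begin{equation}\label{conj}
\xi(w+\omega)-\xi(w)=u(w+\xi(w))-\lambda,\qquad|\lambda-\av u|\le C\|u\|^2/\gamma.
\end{equation}
\end{lem}

\begin{proof}
All constants depend only on $r$. Write $v^+(w)=v(w+\omega)$ and $r_j=r(1+2^{-j})$. Start with $\xi_0=0$, $\lambda_0=0$. Suppose that $|\xi_j|\le r/4$ and $|\xi_j'|\le1/4$ on $S_{r_j}$. On this annulus put
$$e_j=u\circ({\rm id}+\xi_j)-\lambda_j-\xi_j^++\xi_j,\qquad E_j=\|e_j\|/\gamma,\qquad \ell=1+\xi_j'.$$
Let $\nu=\av{e_j/\ell^+}/\av{1/\ell^+}$, so that $|\nu|\le2\|e_j\|$. The right side of the equation
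$$v^+-v=(e_j-\nu)/\ell^+$$
has mean zero. By~(\ref{dio}) and Fourier expansion, the solution $v$ of mean zero satisfies $|v|\le C2^{3j}E_j$ for $|\im w|<(r_j+r_{j+1})/2$.

Set $\xi_{j+1}=\xi_j+\ell v$ and $\lambda_{j+1}=\lambda_j+\nu$. By Cauchy's estimate,
\begin{equation}\label{incr}
|\xi_{j+1}-\xi_j|+|\xi_{j+1}'-\xi_j'|\le C2^{4j}E_j\qquad\text{on }S_{r_{j+1}}.
\end{equation}
Since $e_j'=(1+u'\circ({\rm id}+\xi_j))\ell-\ell^+$, the new error is
$$e_{j+1}=e_j'v+\big[u\circ({\rm id}+\xi_{j+1})-u\circ({\rm id}+\xi_j)-\ell v\cdot u'\circ({\rm id}+\xi_j)\big].$$
On $S_{3r}$ we have $|u''|\le C\gamma$. So, as long as $|\xi_{j+1}|\le r/4$,
$$E_{j+1}\le C2^{6j}E_j^2.$$
Now $E_0\le\kappa$. For $\kappa$ small, induction gives $E_j\le2^{-7j}E_0$, and~(\ref{incr}) keeps $|\xi_j|+|\xi_j'|\le CE_0$ within the required bounds.

Hence $\xi_j\to\xi$ on $S_r$ and $\lambda_j\to\lambda$, uniformly in $u$. The limits solve the equation in~(\ref{conj}), and $|\xi|\le C\|u\|/\gamma$. Averaging the equation gives $\lambda=\av{u\circ({\rm id}+\xi)}$, which yields the estimate for $\lambda$.
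\end{proof}

\subsection{Rings of nearby maps}

Let $f$ have $h$ marked cycles of rings, with arbitrary rotation numbers $\alpha_1,\dots,\alpha_h$. By Theorem~\ref{indep} there are holomorphic coordinates
$$(t,y)\in\C^h\times\C^{2d+1-h},\qquad t_j=\theta_j-\alpha_j,$$
centered at $f$. Fix any such coordinates, and use the maximum norm.

\begin{prop}\label{many}
For every small $\epsilon>0$ there are a set $\Omega\subset\R^h$ of positive measure, a set $Z\subset\{|t|\le2\epsilon,\ |y|\le\epsilon\}$ of maps with at least $h$ cycles of Herman rings, and a Lipschitz map $\omega:Z\to\Omega$, such that $(\omega,y)$ maps $Z$ onto $\Omega\times\{|y|\le\epsilon\}$.
\end{prop}

\begin{proof}
We may assume $h\ge1$. Choose $r$ such that all the uniformizations $\phi_j$ of the chosen rings are defined on $S_{5r}$. Consider the functions $u_{j,g}$ of~(\ref{Fg}) on $S_{4r}$. There is $M$, independent of $\epsilon$, such that for $|t|\le2\epsilon$, $|y|\le\epsilon$, $|\omega_j-\alpha_j|\le\epsilon$,
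$$F_{j,g}(w)=w+\omega_j+\hat u_j(w),\qquad\|\hat u_j\|\le M\epsilon,\qquad\av{\hat u_j}=t_j+\alpha_j-\omega_j.$$
With $\kappa$, $C$ from Lemma~\ref{kam}, fix an integer $L\ge\max(M/\kappa,CM^2)$, and put $\gamma=L\epsilon$. We assume $\gamma\le1$.

{\it The set $\Omega$.} Let $\Omega_j$ consist of the points of $[\alpha_j-\epsilon,\alpha_j+\epsilon]$ which satisfy~(\ref{dio}). Since $\alpha_j$ is irrational, for small $\epsilon$ the conditions with $l\le10L$ exclude nothing. Each of the other conditions excludes at most $2\epsilon l+3\le5l$ intervals of length $2\gamma/l^3$. Their total length is at most
$$10L\epsilon\sum_{l>10L}l^{-2}\le\epsilon.$$
So $\Omega=\Omega_1\times\dots\times\Omega_h$ has positive measure.

{\it The set $Z$.} Fix $\omega\in\Omega$ and $|y|\le\epsilon$. Lemma~\ref{kam}, applied to each $\hat u_j$, gives a continuous map $\lambda(t)\in\C^h$ with
$$|\lambda(t)-(t+\alpha-\omega)|\le CM^2\epsilon/L\le\epsilon.$$
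Thus $t\mapsto t-\lambda(t)$ sends the polydisk $|t|\le2\epsilon$ into itself. By Brouwer's theorem, $\lambda(t)=0$ for some $t$. Let $Z$ consist of the maps $g=(t,y)$ obtained in this way for all $\omega$ and $y$. For such $g$, the maps $H_j={\rm id}+\xi_j$ are univalent on $S_r$, and
$$F_{j,g}(H_j(w))=H_j(w+\omega_j).$$

{\it The maps of $Z$ have $h$ cycles of rings.} Let $n_j$ be the periods. The closed annuli $f^i(\phi_j(\overline S_{3r}))$, $0\le i<n_j$, $1\le j\le h$, are pairwise disjoint. Every component of the complement of their union meets $J(f)$. Hence it contains a repelling periodic point of $f$, and so one of $g$, if $\epsilon$ is small.

The curves $g^i(\phi_j(H_j(\R/\Z)))$ are invariant circles of rotation domains of $g$. For small $\epsilon$, each of them lies in the corresponding annulus and goes once around it. So $J(g)$ has points on both sides of each curve, and between any two of them. It follows that these rotation domains are Herman rings and are pairwise distinct.

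{\it The Lipschitz estimate.} Take two solutions $(g,\omega)$ and $(\tilde g,\tilde\omega)$, and drop the index $j$. The bounds on $\xi$ show that $H(S_r)\supset S_{r/2}$ and that $|(H^{-1})'|\le2$ on $S_{r/2}$. The curve $\tilde H(\R/\Z)$ and its image under $F_g$ lie in $S_{r/2}$. The function $\zeta(x)=H^{-1}(\tilde H(x))-x$ is periodic, and
$$\tilde\omega-\omega+\zeta(x+\tilde\omega)-\zeta(x)=H^{-1}(F_{\tilde g}(\tilde H(x)))-H^{-1}(F_g(\tilde H(x))).$$
Averaging over $x$ gives $|\tilde\omega-\omega|\le2\|u_{\tilde g}-u_g\|$. So $\omega$ is a well-defined Lipschitz function of $g\in Z$.
\end{proof}

\subsection{Concluding argument}

Put $m=p+s+c$. By~(\ref{fs}) and Shishikura's theorem, there is a map $f\in X_d(a,0,m,0,h)$. Let $e^{2\pi i\beta_l}$, $1\le l\le m$, be the multipliers of $m$ of its Siegel cycles. By Theorem~\ref{indep}, we can choose the coordinates $(t,y)$ so that the multipliers of the continued cycles are $e^{2\pi i(\beta_l+y_l)}$. Apply Proposition~\ref{many}, with $\epsilon$ so small that the $a$ attracting cycles persist.

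Cremer's theorem provides a dense $G_\delta$ set ${\cal C}$ of irrational numbers such that every cycle of a rational map of degree at least two with rotation number in ${\cal C}$ is a Cremer cycle, see~\cite[\S11]{Mi}. Let $Z'$ consist of those maps of $Z$ for which $y_1,\dots,y_m$ are real and

(i) $p$ of the numbers $\beta_l+y_l$ take fixed rational values;

(ii) $s$ further ones are Diophantine;

(iii) the remaining $c$ belong to ${\cal C}$.

\noindent Then $Z'\subset X$.

Let $c=0$. Map $g\in Z'$ to the collection formed by $\omega(g)$, the $s$ coordinates in (ii), and the complex coordinates $y_l$ with $l>m$. This map is Lipschitz. By Proposition~\ref{many}, its image has positive Lebesgue measure in a real space of dimension
$$h+s+2(2d+1-h-m)=k.$$
Hence ${\cal H}^k(X)>0$.

Let $c\ge1$, and denote the coordinates in (iii) by $x_1,\dots,x_c$. Add the differences $x_2-x_1,\dots,x_c-x_1$ to the same collection. These differences take all sufficiently small values, because finitely many translates of ${\cal C}$ have a dense intersection (an argument of Erd\H os~\cite{Er}). So now the image has positive measure in a space of dimension
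$$h+s+(c-1)+2(2d+1-h-m)=k-1,$$
and ${\cal H}^{k-1}(X)>0$. Together with Sect.~\ref{supper}, this proves Theorem~\ref{main}.

\section{Proof of Theorem~\ref{fam}}\label{sfam}

We use Risler's theorem~\cite{Ri} in the form of~\cite[Theorem 1.5]{GY}. Let $\alpha$ be a Brjuno number and $R_\alpha(w)=w+\alpha$. Consider the affine Banach space of maps $R_\alpha+u$, with $u$ holomorphic on $S_{4r}$ and continuous up to the boundary. {\it This space contains a local complex submanifold ${\cal V}\ni R_\alpha$ of codimension one, such that every $G\in{\cal V}$ is conjugate to $R_\alpha$ by a univalent map $H_G:S_{2r}\to\C/\Z$.} That is, $H_G\circ G=H_G+\alpha$ where both sides are defined.

Normalize $H_G(0)=0$. These univalent maps form a normal family, and any limit as $G\to R_\alpha$ commutes with $R_\alpha$. So $H_G\to{\rm id}$ locally uniformly. In particular, $G$ has an invariant curve close to $\R/\Z$. By Lemma~\ref{drift}, every vector $u$ tangent to ${\cal V}$ at $R_\alpha$ has $\im\av u=0$. The same applies to $iu$, so $\av u=0$. Therefore the constants are transverse to ${\cal V}$.

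Fix $n$ and a finite union $Q$ of closed disks of a countable base. Let $E$ be the set of parameters $t$ for which $f_t$ has a non-persistent ring of period $n$ with a Brjuno rotation number, whose uniformization $\phi:S_{8r}\to A$ satisfies
$$\phi(\R/\Z)\subset Q\subset\phi(S_r).$$
Here $r$ depends on $t$. It is enough to prove that each of the countably many sets $E$ is null.

Let $t_0\in E$. Define $F_t$ on $S_{4r}$ by~(\ref{Fg}), using the ring of $f_{t_0}$. By the Implicit Function Theorem there is a holomorphic function $\lambda$ near $t_0$ such that
$$\lambda(t_0)=0,\qquad G_t:=F_t-\lambda(t)\in{\cal V}.$$
Since the ring does not persist, $\lambda\not\equiv0$. Write $H_t=H_{G_t}$. As $t\to t_0$, uniformly in $w\in S_r$,
$$H_t(F_t(w))-H_t(w)-\alpha=H_t(G_t(w)+\lambda(t))-H_t(G_t(w))=\lambda(t)(1+o(1)).$$
For $t\in E$, the map $F_t$ has an infinite orbit in $\phi^{-1}(Q)\subset S_r$, and $\im H_t$ is bounded along it. Hence
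$$\im\lambda(t)=o(|\lambda(t)|)\qquad\text{as }t\to t_0\text{ in }E.$$
In a chart, let $P(t-t_0)$ be the lowest homogeneous term of $\lambda$, and $q\ge1$ its degree. Then $\im P(t-t_0)=o(|t-t_0|^q)$ on $E$. The cone $\{\im P=0\}$ has measure zero, so $E$ has outer density zero at $t_0$. This holds at every point of $E$. By the Lebesgue density theorem, $E$ is null, and Theorem~\ref{fam} is proved.

\end{document}
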